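\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\D{\partial}
\def\HH{\mathcal H}
\def\XX{\mathcal X}
\def\YY{\mathcal Y}
\def\MM{\mathcal M}
\def\NN{\mathcal N}
\def\PP{\mathcal P}
\def\TT{\mathcal T}
\def\EE{\mathcal E}
\def\dd{\mathfrak d}
\def\la{\langle}
\def\ra{\rangle}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{Gravity Water Waves Below the Strichartz Threshold: The 2D Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study gravity waves on deep water in one surface dimension, with surface velocity in $H^s$. The scaling exponent is $s=1$, and local well-posedness is known for $s\ge\frac54$. Adding lossless Strichartz estimates to the known low regularity energy estimates cannot lead below $s=\frac98$. We pass this threshold: for every $s>\frac{13}{12}$ and nondegenerate data of any size, we prove a priori bounds and construct solutions. Smooth solutions persist for a time controlled by the same norm. The proof combines an exact form of the equations, with cubic null forms as sources, and an interaction Morawetz identity. We do not prove uniqueness of the rough solutions.
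\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the initial value problem for irrotational gravity waves on infinitely deep water, in one surface dimension and with no surface tension.

The fluid occupies the region $\Omega(t)\subset\R^2$ below an asymptotically flat curve $\Sigma(t)$. With gravity normalized to $1$, the velocity $v$ and the pressure $\mathfrak p$ satisfy
\begin{equation}\label{euler}
\begin{cases}
\D_tv+v\cdot\nabla v+\nabla\mathfrak p+e_2=0,\quad \operatorname{div}v=\operatorname{curl}v=0&\text{in }\Omega(t),\\
\mathfrak p=0&\text{on }\Sigma(t).
\end{cases}
\end{equation}
The surface moves with the fluid, and $v\to0$ at infinity. We let $s$ denote the Sobolev regularity of $v$ on the surface, so that the surface itself has regularity $s+\frac12$. The scale invariant exponent is $s=1$, and a central question is how close to it solutions can be constructed.

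Wu \cite{Wu97} proved well-posedness for large $s$. Energy estimates gave $s>\frac32$ in the work of Alazard-Burq-Zuily \cite{ABZ14}, and $s=\frac32$ in that of Hunter-Ifrim-Tataru \cite{HIT}. Strichartz estimates then gave $s>\frac32-\frac1{24}$ \cite{ABZ18} and $s>\frac32-\frac1{10}$ \cite{Ai1}. Ai \cite{Ai2} removed the derivative loss from these estimates and reached $s>\frac{11}8$. Using normal forms in place of dispersion, Ai-Ifrim-Tataru \cite{AIT} obtained $s\ge\frac54$ for data which are small in a critical norm. To our knowledge this is the lowest Sobolev regularity in the literature at which solutions are known to exist. In two or more surface dimensions, Ifrim-Pineau-Tataru \cite{IPT} recently came within $\frac1{12}$ of a derivative of scaling, or closer, for small data. They leave open the present case, where dispersion is weaker and cubic interactions are strongly resonant.

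\

The methods of \cite{Ai2} and \cite{AIT}, taken together, meet an obstruction at $s=\frac98$. The energy estimates of \cite{AIT} need the slope of the surface in $L^2_tC^{1/4}$. A wave packet of frequency $\lambda$, width $\lambda^{-3/4}$ and unit size in $H^s$ stays coherent for unit time and has slope $\lambda^{7/8-s}$, so no Strichartz estimate can supply this norm when $s<\frac98$. The obstruction also has a physical meaning. Stokes' correction to the time frequency of such a packet has size $\lambda^{1/2}(\lambda^{7/8-s})^2=\lambda^{9/4-2s}$, so for $s<\frac98$ its self-interaction is not a perturbation.

The purpose of this article is to show that solutions nevertheless exist, and obey a priori bounds, in a range below $\frac98$. For the cubic Schr\"odinger equation, results of this kind below $L^2$ are due to Christ-Colliander-Tao \cite{CCT} and Koch-Tataru \cite{KT}.

\subsection{Holomorphic coordinates}

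Let $Z(t,\cdot)$ be the conformal map from the lower half plane to $\Omega(t)$, with boundary variable $\alpha$. Our unknowns are
$$X=1/Z_\alpha,\qquad R=(v_1-iv_2)\circ Z.$$
Let $P$ be the projection to negative frequencies and $\bar P=I-P$. We call a function \emph{holomorphic} if its spectrum lies in $(-\infty,0]$. Write $\Delta_hf(\alpha)=f(\alpha)-f(\alpha+h)$ and
$$\la f,g\ra=\frac1{2\pi}\int\Delta_hf\,\Delta_hg\,\frac{dh}{h^2},\qquad
\la f,g,k\ra=\frac1{2\pi}\int\Delta_hf\,\Delta_hg\,\Delta_hk\,\frac{dh}{h^2}.$$
Then $X$ and $R$ are holomorphic, and \eqref{euler} takes the form
\begin{equation}\label{ww}
D_tX=|X|^2R_\alpha-MX,\qquad D_tR=i(1-AX),
\end{equation}
where
$$D_t=\D_t+b\D_\alpha,\quad b=2\Re P(R\bar X),\quad A=1+\la R,\bar R\ra,\quad M=2\Re(R_\alpha\bar X)-b_\alpha.$$
This is the differentiated system of \cite{HIT,AIT}, with $X=1/(1+\mathbf W)$ and $A=1+a$ in their notation. It makes sense whether or not the surface is a graph.

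Let $\HH^s$ be the space of holomorphic pairs for which
$$\|(X,R)\|_{\HH^s}=\|X-1\|_{H^{s-1/2}}+\|R\|_{H^s}$$
is finite. We always take $\|1/X\|_\infty$ over the closed lower half plane, and call $(X,R)$ \emph{nondegenerate} if it is finite. For $s>1$ all terms of \eqref{ww} are well defined distributions, with $bX_\alpha=(bX)_\alpha-b_\alpha X$. We use the following known result on smooth solutions.

\begin{prop}[\cite{Wu97,HIT}]\label{smooth}
Nondegenerate data in $\HH^\infty=\bigcap_s\HH^s$ generate a unique maximal smooth nondegenerate solution of \eqref{ww}. If its lifespan $T^*$ is finite, then for every $\epsilon>0$,
$$\sup_{t<T^*}\big(\|1/X\|_\infty+\|(X,R)\|_{\HH^{1+\epsilon}}\big)+\int_0^{T^*}\big(\|X\|_{C^{1/2+\epsilon}}+\|R\|_{C^{1+\epsilon}}\big)\,dt=\infty.$$
\end{prop}

The criterion comes from the local theory and the energy estimates of \cite{HIT} (see also \cite[Theorem 1]{AIT}), whose two control norms are dominated by the quantities above. The $L^2$ norm of $R$ is propagated by the second equation of \eqref{ww}.

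\subsection{A priori bounds and existence}

Our main result is the following. We write $C^r_*$ for the Zygmund spaces.

\begin{thm}\label{main}
Let $\frac{13}{12}<s<\frac32$ and $K_0\ge1$. There exist $T,C>0$, depending only on $s$ and $K_0$, such that for all data with
\begin{equation}\label{data}
\|(X_0,R_0)\|_{\HH^s}+\|1/X_0\|_\infty\le K_0,
\end{equation}
the system \eqref{ww} has a solution $(X,R)\in C([0,T];\HH^s)$ with the following properties:
\begin{enumerate}[i)]
\item $\|(X,R)(t)\|_{\HH^s}\le C\|(X_0,R_0)\|_{\HH^s}$ and $\|1/X(t)\|_\infty\le2K_0$ on $[0,T]$,
\item $\|X-1\|_{L^6([0,T];C_*^{s-11/12})}+\|R\|_{L^6([0,T];C_*^{s-5/12})}\le C\|(X_0,R_0)\|_{\HH^s}$,
\item it is a locally uniform limit of smooth solutions, and it is the smooth solution if the data belong to $\HH^\infty$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $\frac{13}{12}<s<\frac32$.
\begin{enumerate}[i)]
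\item If a smooth solution has finite lifespan $T^*$, then $\|(X,R)\|_{\HH^s}+\|1/X\|_\infty\to\infty$ as $t\to T^*$.
\item Data of sufficiently small size $\epsilon$ in $\HH^s$ generate a solution on a time interval of length $c\,\epsilon^{-1/(2s-2)}$.
\end{enumerate}
\end{cor}

\begin{rem}
We comment on the scope of these results.
\begin{itemize}
\item The distance to scaling is $\frac1{12}$, compared with $\frac38$ in \cite{Ai2} and $\frac14$ in \cite{AIT}. No smallness is assumed.
\item Unlike those works, we prove neither uniqueness nor continuous dependence for rough data. We also do not treat a bottom, which \cite{Ai2} allows.
\item We do not claim that $\frac{13}{12}$ is optimal. As $s\downarrow\frac{13}{12}$, the exponent in Corollary \ref{cor}(ii) tends to $-6$. The lifespan $\epsilon^{-8}$ conjectured by Ifrim-Tataru \cite{IT2} for conservative cubic flows corresponds under scaling to $s=\frac{17}{16}$.
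\end{itemize}
\end{rem}

\subsection{Overview of the argument}

We use no parametrix and no normal form transformation. The proof has three ingredients.

First, we take as unknowns the holomorphic parts $p$ and $q$ of the two coefficients $b$ and $|X|^2$. They solve an exact system whose holomorphic sources are cubic. These identities are a form of the ones Wu found in her work on quartic integrability \cite[Section 2]{Wu20}, and we give a direct proof. What matters here is that each source contains the factor $\Im(\Delta_hX\,\Delta_h\bar R)$, which vanishes on a linear travelling wave.

Second, we localize in frequency in the coordinate $y$ defined by $\D_y=|X|^2\D_\alpha$. In this coordinate the derivative of the transport coefficient is $M$, an integral of the same null form. The resonant self-interaction is thus placed in the coordinate, and we never have to follow the phase of a packet. Related changes of variable appear in \cite{Wu09,ABZ11}.

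Third, the localized system has local conservation laws, and these give an interaction Morawetz identity which controls precisely this null form in $L^2_{t,y}$. The same identity yields transversal bilinear estimates and an $L^6L^\infty$ estimate. It is modelled on that of Planchon-Vega \cite{PV}. The use of such identities inside a frequency envelope bootstrap for cubic flows is due to Ifrim-Tataru \cite{IT1,IT3}. Translation averaged bilinear bounds and advected Morawetz functionals were used for higher dimensional water waves in \cite{IPT}.

A cubic source term is then estimated in $L^1L^2$ by putting a null or transversal pair in $L^2L^2$ and the remaining factor in $L^2L^\infty$. This succeeds when $s>\frac{13}{12}$.

\

Section \ref{s:not} fixes notation. In Section \ref{s:loc} we reduce Theorem \ref{main} to dyadic bounds under a bootstrap assumption. Section \ref{s:eq} derives the equations for $p$ and $q$. In Section \ref{s:bil} we prove the bilinear and Strichartz estimates in the coordinate $y$, and in Section \ref{s:cov} we carry them to the coordinate $\alpha$. Sections \ref{s:coef} and \ref{s:src} estimate the coefficients and the sources.

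\section{Notation}\label{s:not}

\subsection{Regularity indices}
Fix $s\in(\frac{13}{12},\frac32)$, and choose $\kappa,\sigma_0,\sigma_1$ with
$$\tfrac16<\kappa<\tfrac15,\qquad \sigma_0=\tfrac14+2\kappa<s-\tfrac12<\sigma_1,\qquad \tfrac{11}{12}<\sigma_1<1.$$
Thus $\sigma_0>\frac7{12}$ and $2\kappa<\frac12<3\kappa<1$. Frequencies $\lambda,\mu,\nu$ range over $\{1,2,4,\dots\}$. A positive sequence $c_\lambda$ is \emph{admissible} if $\lambda^{\sigma_0}c_\lambda$ is nonincreasing and $\lambda^{\sigma_1}c_\lambda$ is nondecreasing. Time norms are taken on $I=[0,T]$, $T\le1$.

\subsection{Frequency decomposition}
Let $S_\lambda$ be the usual Littlewood-Paley projections in $\alpha$. We write $f_\lambda=S_\lambda f$, with the convention $X_1=S_1(X-1)$. A \emph{symbol at frequency $\mu$} is a smooth function $m$ supported in $[-C\mu,-\mu/C]$ with $|m^{(j)}|\lesssim\mu^{-j}$. We set $k_\mu(h)=\mu(1+\mu|h|)^{-10}$. If $f$ has spectrum $O(\mu)$, then $|f|+\mu^{-1}|f'|\lesssim k_\mu*|f|$.

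\subsection{Quantities from the water waves system}
Let $(X,R)$ be a smooth solution, and put
$$\Gamma=|X|^2,\qquad p=P(R\bar X),\qquad q=P(\Gamma-1),$$
so that $b=p+\bar p$ and $\Gamma=1+q+\bar q$. The letter $\theta_\mu$ stands for any of
$$X_\mu,\qquad q_\mu,\qquad\mu^{1/2}R_\mu,\qquad\mu^{1/2}p_\mu,$$
or their conjugates. For a bilinear expression such as $A-1$, we let $A^{(\nu)}$ be the part of its dyadic expansion in which the larger input frequency is $\nu$. It has spectrum $O(\nu)$. For a large dyadic constant $\Lambda$, let
$$A^{[\lambda]}=1+\la S_{\le\lambda/\Lambda}R,\overline{S_{\le\lambda/\Lambda}R}\ra=1+\sum_{\nu\le\lambda/\Lambda}A^{(\nu)}\ge1.$$

\subsection{The coordinate $y$}
Let $y=\int_0^\alpha\Gamma^{-1}\,d\alpha'$ and $\beta=D_ty$. By \eqref{ww} we have $D_t\Gamma=\Gamma(b_\alpha-M)$. Hence, in the coordinates $(t,y)$,
$$\D_y=\Gamma\D_\alpha,\qquad D_t=\D_t+\beta\D_y,\qquad\beta_y=M.$$
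We regard all quantities as functions on the surface, written in either coordinate. The operators $P,S_\lambda,\Delta_h$ always refer to $\alpha$. We write $S^y_\lambda$ for the projections in $y$, and $\Pi_\lambda$, $\lambda\ge2$, for the negative frequency part of $S_\lambda^y$.

Let $J_\lambda$ be convolution in $y$ with $\lambda j(\lambda y)$, where $j\ge0$ is a Schwartz function of integral one and spectrum in $[-\frac1{100},\frac1{100}]$. Put
$$\beta^\lambda=J_\lambda\beta,\qquad a^\lambda=J_\lambda A^{[\lambda]},\qquad D^\lambda=\D_t+\beta^\lambda\D_y.$$

\subsection{Averaged norms}
Let $\MM_Hf(x)$ be the mean of $|f|$ on $[x-H,x+H]$. Define
$$\{f,u\}_\lambda=\sup_{H\ge1/\lambda}\|u\,\MM_Hf\|_{L^1L^2},\qquad
[F]^2=\sup_{H>0}\frac1H\int_I\iint_{|x-x'|\le H}|F(t,x,x')|^2\,dx\,dx'\,dt.$$
In a product inside $[\,\cdot\,]$, the first factor is evaluated at $x$ and the second at $x'$. A bi-Lipschitz change of $x$ alters these quantities by bounded factors, so $x$ may be either $\alpha$ or $y$.

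An even kernel which decreases in $|h|$ is a superposition of normalized indicators of intervals $[-H,H]$. With Cauchy-Schwarz, this gives the following facts, which we use freely.
\begin{itemize}
\item For such a kernel $k$, $\int k(h)\|F(t,x,x+h)\|_{L^2L^2}\,dh\lesssim\|k\|_{L^1}[F]$. Also $\|F(t,x,x)\|_{L^2L^2}\lesssim[F]$.
\item Convolving $|F|$ in either variable, or $|f|$, with such a kernel of bounded mass increases $[F]$ or $\{f,u\}_\lambda$ by a bounded factor at most. So does replacing $u$ by $k_\lambda*|u|$.
\item If $F$ has spectrum $O(\mu)$ in $x$, it suffices to take $H\ge1/\mu$ in $[F]$. If $f$ has spectrum $O(\lambda)$, then $\|fu\|_{L^1L^2}\lesssim\{f,u\}_\lambda$.
\end{itemize}
Since $\beta_y=M$, for $\nu\ge\mu$ and $|y-y'|+\mu^{-1}\lesssim H$ we have
\begin{equation}\label{betadiff}
|\beta^\mu(y)-\beta^\nu(y')|+|\beta^\mu(y)-\beta(y')|\lesssim H\sum_{j\ge0}2^{-j}\MM_{2^jH}M(y').
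\end{equation}

\subsection{A priori quantities}
A \emph{pair at frequency $\lambda$} is a pair $(U,V)$ with $y$-spectrum in $[-3\lambda,-\lambda/3]$. We attach to it
$$u=(\lambda^{1/2}U,V),\qquad F=D^\lambda U+ia^\lambda V,\qquad G=D^\lambda V-U_y,$$
and the norms
\begin{align*}
\|u\|_{\YY_\lambda}&=\|(\lambda^{1/2}F,G)\|_{L^1L^2}+\{M,u\}_\lambda+\{D^\lambda a^\lambda,u\}_\lambda,\\
\|u\|_{\XX_\lambda}&=\|u\|_{L^\infty L^2}+\|u\|_{\YY_\lambda}.
\end{align*}
For $\lambda\ge2$, let $u_\lambda$ correspond to $(U_\lambda,V_\lambda)=\Pi_\lambda(p,q)$, and let $u_1=0$. Finally, for admissible $c$, put
\begin{align*}
N(c)&=\sup_\lambda c_\lambda^{-1}\big(\|(X_\lambda,\lambda^{1/2}R_\lambda)\|_{L^\infty L^2}+\|u_\lambda\|_{\XX_\lambda}\big),\qquad d_\lambda=N(c)\,c_\lambda,\\
B(t)&=1+\sup_\mu\mu^\kappa\|(X_\mu,\mu^{1/2}R_\mu)(t)\|_{L^\infty}.
\end{align*}

\section{Frequency Localization}\label{s:loc}

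\subsection{Dyadic decomposition}
We deduce Theorem \ref{main} from a dyadic bound for smooth solutions. We say that $c$ \emph{dominates the data} if $\|(X_\lambda,\lambda^{1/2}R_\lambda)(0)\|_{L^2}\le c_\lambda$ for all $\lambda$.

\begin{prop}\label{dyadic}
There exist $T_0,C>0$, depending only on $s$ and $K_0$, with the following property. Let $(X,R)$ be a smooth solution on $[0,T]$, $T\le T_0$, whose data satisfy \eqref{data}. Then $\|1/X\|_\infty\le2K_0$ and $\|\D_t(X,R)\|_{H^{-1}}\le C$ on $[0,T]$. Moreover, for every admissible $c$ dominating the data,
$$\|\theta_\lambda\|_{L^\infty L^2}+\lambda^{-5/12}\|\theta_\lambda\|_{L^6L^\infty}\le Cc_\lambda.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
First let the data be smooth. A large multiple of $\lambda^{-\sigma_1}$ dominates them. Since $\sigma_1-\frac5{12}>\frac12$, Proposition \ref{dyadic} bounds the quantities in Proposition \ref{smooth} up to time $\min(T_0,T^*)$. Hence $T^*>T_0$.

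For general nonzero data we use a frequency envelope in the sense of Tao \cite{Tao},
$$c_\lambda=\sup_\mu\ \min\big((\mu/\lambda)^{\sigma_0},(\mu/\lambda)^{\sigma_1}\big)\|(X_\mu,\mu^{1/2}R_\mu)(0)\|_{L^2}.$$
It is admissible, and $\sum\lambda^{2s-1}c_\lambda^2\lesssim\|(X_0,R_0)\|_{\HH^s}^2$. The smooth data $(X_0,R_0)(\alpha-i/n)$ satisfy \eqref{data} and are dominated by $c$. Their solutions $(X^n,R^n)$ exist on $[0,T_0]$ and obey Proposition \ref{dyadic} with this $c$.

By Arzel\`a-Ascoli, a subsequence converges locally uniformly to a pair $(X,R)$ obeying the same bounds. These imply (i) and (ii). Each dyadic piece is Lipschitz in time with values in $L^2$, and the tails are controlled by $c$, so $(X,R)\in C([0,T_0];\HH^s)$.

For each $t$, the functions $R^n$ and $b^n$ are bounded in $H^s$ and converge weakly to $R$ and $b$. They therefore converge in $H^1_{loc}$. Also $A^n\to A$ pointwise and boundedly, by dominated convergence, because $R^n$ is bounded in $C^{7/12}$. We can thus pass to the limit in \eqref{ww}.
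\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) is immediate. For (ii), apply Theorem \ref{main} to the rescaled data $(X_0(\lambda\alpha),\lambda^{-1/2}R_0(\lambda\alpha))$ with $\lambda^{s-1}=\epsilon^{-1}$. They have size $O(1)$ in $\HH^s$. Scaling back multiplies time by $\lambda^{1/2}$.
\end{proof}

\subsection{The bootstrap}
Let $c^0_\lambda=C_0\lambda^{-\sigma_0}$ dominate the data. Here and below, $C_0$ denotes constants depending only on $s$ and $K_0$. We assume
\begin{equation}\label{boot}
N(c^0)\le K,\qquad\|B\|_{L^6}\le1.
\end{equation}
We will choose first $K$, then $\Lambda$, and lastly $T_0$. Implicit constants may depend on $K$ and $\Lambda$, but not on $c$ or $T$. Any estimate involving $d_\lambda$ holds in particular with $d_\lambda$ replaced by $\lambda^{-\sigma_0}$. Note that $\|B\|_{L^2}+\|B^3\|_{L^1}\lesssim T^{1/3}$.

We record some consequences of \eqref{boot}. As $\bar X$ has no negative frequencies, $p_\mu$ and $q_\mu$ involve only frequencies $\gtrsim\mu$ of $R$ and $X-1$. So
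\begin{equation}\label{basic}
\|\theta_\mu\|_{L^\infty L^2}\lesssim d_\mu,\qquad\|\theta_\mu(t)\|_{L^\infty}\lesssim B(t)\mu^{-\kappa}.
\end{equation}
Thus $X,q\in C^\kappa$ and $R,p\in C^{1/2+\kappa}$ with norms $O(B)$. By Bernstein's inequality, also $X,q\in C^{1/12}$ and $R,p\in C^{7/12}$ with norms $O(1)$.

The equations give $\|\D_t(X,R)\|_{H^{-1}}\lesssim d_1$. Interpolating, we get $\|X(t)-X_0\|_\infty\le1/(2K_0)$ if $T_0$ is small. Therefore $\|1/X\|_\infty\le2K_0$ and $\|X\|_\infty\le C_0$, and $\alpha\mapsto y$ is bi-Lipschitz with constant $C_0$.

For $\mu\le\nu$, the kernel
\begin{equation}\label{ell}
h^{-2}\min(1,\mu|h|)\min(1,\nu|h|)\quad\text{has mass}\quad\lesssim\ell_{\mu\nu}:=\mu\log(2\nu/\mu),
\end{equation}
and it is even and decreasing in $|h|$. With \eqref{basic}, it gives
\begin{equation}\label{Aholder}
\|A^{(\nu)}\|_{L^\infty}\lesssim B^2\nu^{-2\kappa},\qquad
|a^\mu(y)-a^\nu(y')|\lesssim B^2(|y-y'|+\mu^{-1})^{2\kappa}\quad(\mu\le\nu).
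\end{equation}
The $C^{7/12}$ bound on $R$ gives $1\le a^\lambda\lesssim1$, with a constant independent of $\Lambda$.

\begin{prop}\label{key}
Assume \eqref{boot}, with $\Lambda$ large and $T$ small depending on $K$. If $c$ is admissible and dominates the data, then
\begin{align}
\|\theta_\lambda\|_{L^6L^\infty}&\lesssim\lambda^{5/12}d_\lambda,\label{kS}\\
\|u_\lambda\|_{\YY_\lambda}&\lesssim T^{1/3}d_\lambda,\label{kY}\\
\|u_\lambda\|_{L^\infty L^2}&\le C_0c_\lambda+CT^{1/6}d_\lambda,\label{kE}\\
\|(X_\mu,\mu^{1/2}R_\mu)\|_{L^\infty L^2}&\le C_0\sum_{\mu/C_0\le\lambda\le C_0\mu}\|u_\lambda\|_{L^\infty L^2}+C\mu^{-1/12}d_\mu\qquad(\mu\ge C_0).\label{kR}
\end{align}
\end{prop}

\begin{proof}[Proof of Proposition \ref{dyadic}]
Use \eqref{kR} for $\mu>\mu_0$, and the bound on $\D_t(X,R)$ for $\mu\le\mu_0$. Together with \eqref{kY} and \eqref{kE}, this gives
$$N(c)\le C_0+\big(C\mu_0^{-1/12}+C(\mu_0)T^{1/6}\big)N(c).$$
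For a smooth solution $N(c)$ is finite. Taking $\mu_0$ large and then $T_0$ small, we get $N(c)\le2C_0$. By \eqref{kS} and Bernstein's inequality,
$$\|B\|_{L^6}\lesssim T^{1/6}+\sum_\mu\mu^\kappa\min(\mu^{5/12-\sigma_0},T^{1/6}).$$
This tends to $0$ with $T$, since $\kappa+\frac5{12}-\sigma_0=\frac16-\kappa<0$. With $K=4C_0$, both bounds in \eqref{boot} are therefore strictly improved.

The two quantities in \eqref{boot} are continuous in $T$. The bounds hold for small $T$, since $\|u_\lambda(0)\|_{L^2}\le C_0c^0_\lambda$ (see the end of Section \ref{s:cov}). So \eqref{boot} holds up to $T_0$, and the proposition follows from $N(c)\le2C_0$ and \eqref{kS}.
\end{proof}

It remains to prove Proposition \ref{key}, and we assume \eqref{boot} from now on. When a frequency is of size $O(1)$, the Strichartz and bilinear bounds below follow from H\"older's and Bernstein's inequalities. Likewise, the estimates for an output frequency $O(1)$ follow from \eqref{basic} and the equations. We omit these cases.

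\section{The Projected Equations}\label{s:eq}

For holomorphic $f,g$ define the real null form
$$\NN_h[f,g]=i(\Delta_hg\,\Delta_h\bar f-\Delta_hf\,\Delta_h\bar g),\qquad M[f,g]=\frac1{2\pi}\int\NN_h[f,g]\,\frac{dh}{h^2}.$$
Also let
$$\TT f=\frac1{2\pi}\int\NN_h[R,X]\,\Delta_hf\,\frac{dh}{h^2},\qquad\PP f=P(\bar Xf).$$

\begin{prop}\label{eqs}
We have $M=M[R,X]$, and
\begin{align}
D_tp+iq&=-\PP\TT R+\bar P(\bar p\,p_\alpha),\label{peq}\\
D_tq-\D_yp&=-\PP\TT X-\bar PM[p,q].\label{qeq}
\end{align}
\end{prop}

\begin{proof}
The symbol of $\la\cdot,\cdot\ra$ is $\frac12(|\xi|+|\eta|-|\xi+\eta|)$. Hence for holomorphic $f,g,k$,
\begin{equation}\label{two}
\la f,g\ra=0,\qquad i\la f,\bar k\ra=f\bar k_\alpha-\D_\alpha\bar P(f\bar k).
\end{equation}
In particular $p_\alpha=\bar XR_\alpha+i\la R,\bar X\ra$, which gives $M=i\la X,\bar R\ra-i\la R,\bar X\ra=M[R,X]$.

For arbitrary functions, $\Delta_hf\Delta_hg=f\Delta_hg+g\Delta_hf-\Delta_h(fg)$, so
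\begin{equation}\label{three}
\la f,g,k\ra=f\la g,k\ra+g\la f,k\ra-\la fg,k\ra.
\end{equation}
For holomorphic $f,g,k$, \eqref{two} and \eqref{three} give $P\la f,g,\bar k\ra=P\big(f\la g,\bar k\ra+ig\,\D_\alpha\bar P(f\bar k)\big)$. Thus
\begin{equation}\label{PT}
P\TT f=P\big(Mf-X\D_\alpha\bar P(f\bar R)+R\,\D_\alpha\bar P(f\bar X)\big).
\end{equation}

Let $f=R$ or $f=X$. In the second case we read $\PP f$ as $q$ and $\bar P(f\bar X)$ as $\bar q$. We have $D_t\bar X=\bar X(X\bar R_\alpha-M)$, and $b-R\bar X$ has no negative frequencies. Therefore
\begin{align*}
PD_t\PP f&=PD_t(\bar Xf)-P\big(R\bar X\,\D_\alpha\bar P(f\bar X)\big)\\
&=\PP\big(D_tf+(X\bar R_\alpha-M)f-R\,\D_\alpha\bar P(f\bar X)\big)\\
&=\PP\big(D_tf+iX\la f,\bar R\ra-\TT f\big).
\end{align*}
The last step uses $\PP=\PP P$, \eqref{PT} and \eqref{two}. By \eqref{ww},
$$D_tR+iX\la R,\bar R\ra=i(1-X),\qquad D_tX+iX\la X,\bar R\ra=X\big(\bar XR_\alpha+i\la R,\bar X\ra\big)=Xp_\alpha.$$
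This gives the negative frequency parts of \eqref{peq} and \eqref{qeq}. The positive frequency parts of their left sides are $\bar P(\bar pp_\alpha)$ and $\bar P(\bar pq_\alpha-\bar qp_\alpha)$. The latter is $-\bar PM[p,q]$, by \eqref{two}.
\end{proof}

\section{Bilinear and Strichartz Estimates}\label{s:bil}

In this section we work in the coordinate $y$.

\subsection{Conservation laws}
For a pair at frequency $\lambda$, write $a=a^\lambda$ and define the densities
$$n=\Re(U\bar V),\qquad r=\Im(U\bar V),\qquad w=\Im(U\bar U_y),\qquad e=a|V|^2+w.$$
Let $\mathbf D\rho=\D_t\rho+\D_y(\beta^\lambda\rho)$. Using $D^\lambda U=-iaV+F$ and $D^\lambda V=U_y+G$, we compute
\begin{equation}\label{laws}
\mathbf De\equiv\D_y(an),\qquad\mathbf Dn\equiv\tfrac12\D_y|U|^2,\qquad\mathbf Dr\equiv w-a|V|^2,\qquad\mathbf D|U|^2\equiv-2ar.
\end{equation}
Each omitted term contains one of $F$, $F_y$, $G$, $\beta^\lambda_y$, $D^\lambda a$. No term with $a_y$ is omitted. Since $F$ has spectrum $O(\lambda)$, the four errors are bounded in $L^1_{t,y}$ by $\|u\|_{L^\infty L^2}\|u\|_{\YY_\lambda}$ times $1$, $\lambda^{-1/2}$, $\lambda^{-1/2}$, $\lambda^{-1}$ respectively.

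As $U$ has negative frequencies, $\int e\,dy\ge\frac13\|u\|_{L^2}^2$. The first law therefore gives
\begin{equation}\label{energy}
\|u\|_{L^\infty L^2}^2\le3\int e(0)\,dy+C\|u\|_{L^\infty L^2}\|u\|_{\YY_\lambda}.
\end{equation}

\subsection{The interaction functional}

\begin{lem}\label{mor}
Let $(U_1,V_1)$ and $(U_2,V_2)$ be pairs at frequencies $\mu\le\nu$. Then
$$[U_1\bar V_2-V_1\bar U_2]\lesssim\mu^{-1/4}\|u_1\|_{\XX_\mu}\|u_2\|_{\XX_\nu}.$$
\end{lem}

\begin{proof}
Normalize both norms to $1$, and fix $H\ge1/\mu$. Quantities with index $1$ are evaluated at $y$, and those with index $2$ at $y'$. Let $\chi$ be bounded with $\chi'=H^{-1}\chi_0(\cdot/H)$, where $\chi_0\in C_c^\infty$ and $\chi_0\ge1_{[-1,1]}$. Set
$$\mathcal I(t)=\iint\chi(y-y')(n_1e_2-e_1n_2)+\tfrac12\chi'(y-y')\big(|U_1|^2r_2+r_1|U_2|^2\big)\,dy\,dy'.$$
Then $|\mathcal I|\lesssim\mu^{-1/2}$.

We differentiate using \eqref{laws}. The errors in \eqref{laws} contribute $O(\mu^{-1/2})$ after integration in time. The transport terms multiply the two densities above by $(\beta^\mu(y)-\beta^\nu(y'))\chi'$ and $(\beta^\mu(y)-\beta^\nu(y'))\chi''$. For these we apply \eqref{betadiff}, integrate first in $y$, and use $\{M,u_2\}_\nu\le1$. They also contribute $O(\mu^{-1/2})$.

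The remaining terms of $-\mathcal I'$ are the integral of $\chi'(y-y')$ against
\begin{align*}
&\tfrac12|U_1|^2e_2+\tfrac12e_1|U_2|^2-(a_1+a_2)n_1n_2\\
&\qquad+(a_1+a_2)r_1r_2-\tfrac12|U_1|^2(w_2-a_2|V_2|^2)-\tfrac12(w_1-a_1|V_1|^2)|U_2|^2.
\end{align*}
The terms with $w$ cancel. Put $\zeta=U_1\bar V_2$ and $\eta=V_1\bar U_2$, so that $n_1n_2-r_1r_2=\Re(\zeta\bar\eta)$. The expression equals
$$a_2|\zeta|^2+a_1|\eta|^2-(a_1+a_2)\Re(\zeta\bar\eta)\ge\tfrac12|\zeta-\eta|^2-\tfrac12|a_1-a_2|^2|\eta|^2.$$
By \eqref{Aholder},
\begin{equation}\label{mismatch}
\int_I\iint\chi'(y-y')|a_1-a_2|^2|u_1|^2|u_2|^2\lesssim H^{4\kappa-1}\int_IB^4\,dt\lesssim\mu^{1/2}.
\end{equation}
Since $|\eta|^2\le\mu^{-1}|u_1|^2|u_2|^2$, integrating $\mathcal I'$ over $I$ proves the lemma.
\end{proof}

\subsection{Consequences}

\begin{prop}\label{lin}
Let $\mu\le\nu$. Then
\begin{align}
[U_\mu\bar V_\nu-V_\mu\bar U_\nu]&\lesssim\mu^{-1/2-2\kappa}d_\nu,\label{L1}\\
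[\D_yU_\mu\,\bar U_\nu+U_\mu\,\D_y\bar U_\nu]&\lesssim\mu^{-2\kappa}d_\nu&&\text{if }\nu\lesssim\mu,\label{L2}\\
[\,|u_\mu||u_\nu|\,]&\lesssim\mu^{-2\kappa}d_\nu&&\text{if }\nu/\mu\ge C(K),\label{L3}\\
\|u_\nu\|_{L^6L^\infty}&\lesssim\nu^{5/12}d_\nu.\label{L4}
\end{align}
The constant $C(K)$ does not depend on $\Lambda$.
\end{prop}

\begin{proof}
Since $\mu^{1/4}\|u_\mu\|_{\XX_\mu}\lesssim\mu^{1/4-\sigma_0}=\mu^{-2\kappa}$, Lemma \ref{mor} gives \eqref{L1}. For the other bounds, write $u_1,u_2$ for $u_\mu,u_\nu$, normalized to have norm one.

To a pair $(U,V)$ at frequency $\lambda$ we associate the \emph{derived pair}
$$(\tilde U,\tilde V)=\lambda^{-1/2}(aV,\,iU_y).$$
Its sources are $\lambda^{-1/2}((D^\lambda a)V+aG)$ and $i\lambda^{-1/2}(F_y-\beta_y^\lambda U_y)$, so $\|\tilde u\|_{\XX_\lambda}\lesssim\|u\|_{\XX_\lambda}$. The spectrum grows by at most $\lambda/100$, and we will derive at most twice.

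We have
$$\mu^{1/2}(\tilde U_1\bar V_2-\tilde V_1\bar U_2)+\nu^{1/2}(U_1\bar{\tilde V}_2-V_1\bar{\tilde U}_2)=-i(U_{1,y}\bar U_2+U_1\bar U_{2,y})+(a_1-a_2)V_1\bar V_2.$$
If $\nu\lesssim\mu$, Lemma \ref{mor} and \eqref{mismatch} give $[U_{1,y}\bar U_2+U_1\bar U_{2,y}]\lesssim\mu^{1/4}$. This is \eqref{L2}.

Next let $Q=[\,|u_1||u_2|\,]$, which is finite. Lemma \ref{mor} gives
$$\mu^{1/2}[U_1\bar V_2]\le C\mu^{1/4}+(\mu/\nu)^{1/2}Q.$$
The same bound holds with either or both pairs replaced by derived pairs, because $|\tilde u|\lesssim k_\lambda*|u|$. On the other hand,
$$|u_1|\le\mu^{1/2}(|U_1|+|\tilde U_1|),\qquad|u_2|\lesssim|V_2|+k_\nu*|\tilde V_2|.$$
Hence $Q\le C\mu^{1/4}+C'(\mu/\nu)^{1/2}Q$, where $C'$ depends only on $\sup a$. Absorbing the last term proves \eqref{L3}.

Finally take $u_1=u_2=u$ in the proof of \eqref{L2}. On the diagonal it gives $\|\D_y|U|^2\|_{L^2L^2}\lesssim\nu^{1/4}$. The inequality $\|f\|_{L^\infty}^3\lesssim\|f\|_{L^1}\|f'\|_{L^2}^2$, with $f=|U|^2$, then yields $\|U\|^6_{L^6L^\infty}\lesssim\nu^{-1/2}$. That is, $\nu^{1/2}\|U\|_{L^6L^\infty}\lesssim\nu^{5/12}$. The same argument for the derived pair bounds $V$.
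\end{proof}

\section{Change of Coordinates}\label{s:cov}

\subsection{Comparison of multipliers}
Let
$$\dd(\alpha,h)=|\Delta_hX(\alpha)|+\frac1{|h|}\int_{|h'|\le|h|}|\Delta_{h'}X(\alpha)|\,dh'.$$
By \eqref{basic} and the admissibility of $d$, for every $\mu$ we have
\begin{equation}\label{dbound}
\|\dd(\cdot,h)\|_{L^\infty}\lesssim B|h|^\kappa,\qquad\|\dd(\cdot,h)\|_{L^2}+\mu^{-1/2}\|\dd(\cdot,h)\|_{L^\infty}\lesssim(1+\mu|h|)d_\mu.
\end{equation}

\begin{lem}\label{freeze}
\begin{enumerate}[i)]
\item If $f$ has $\alpha$-spectrum $O(\nu)$, then $\|S^y_\lambda f\|_{L^2}\lesssim\min(1,(\nu/\lambda)^{3/2})\|f\|_{L^2}$.
\item Let $m$ be a symbol at frequency $\mu$. With $\Gamma(\alpha)$ treated as a constant,
$$\big|m(D_y)f(\alpha)-m(\Gamma(\alpha)D_\alpha)f(\alpha)\big|\lesssim\int k_\mu(h)\,\dd(\alpha,h)\,|\Delta_hf(\alpha)|\,dh.$$
\end{enumerate}
\end{lem}

\begin{proof}
Multiplication by $\Gamma$ is bounded on $H^{1/2}$, since $\sigma_0>\frac12$, and $H^{1/2}$ is invariant under bi-Lipschitz maps. As $\D_yf=\Gamma\D_\alpha f$, the change of coordinates is bounded on $H^{3/2}$. This proves (i).

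For (ii), let $Y(h)=y(\alpha+h)-y(\alpha)$ and $\gamma=1/\Gamma(\alpha)$. With $k$ the reflected kernel of $m$,
\begin{equation}\label{kernel}
m(D_y)f(\alpha)=\int k(Y(h))Y'(h)f(\alpha+h)\,dh.
\end{equation}
The frozen operator has kernel $\gamma k(\gamma h)$. Both kernels have integral zero. Their difference is $O(k_\mu\dd)$, because $Y(h)/h\sim1$ and $|Y/h-\gamma|+|Y'-\gamma|\lesssim\dd$.
\end{proof}

Let $m$ be a symbol at frequency $\mu$. It annihilates $\bar X$, so
$$m(D_\alpha)(\bar Xf)=\bar X\,m(D_\alpha)f+O\Big(\int k_\mu(h)|\Delta_hX||\Delta_hf|\,dh\Big).$$
We apply this with $f=R,X$, and apply Lemma \ref{freeze}(ii) to the symbol $m(\cdot/\Gamma(\alpha))$. For $(f,g)=(p,q)$ or $(R,X)$ we obtain
\begin{equation}\label{recover}
m(D_\alpha)(f,g)(\alpha)=\varrho(\alpha)\sum_{\lambda\sim\mu}m\big(D_y/\Gamma(\alpha)\big)(U_\lambda,V_\lambda)(\alpha)+\big(O(\mu^{-1/2}\EE_\mu),O(\EE_\mu)\big).
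\end{equation}
Here $\varrho=1$ or $\varrho=1/\bar X$ respectively, and
$$\EE_\mu=\int k_\mu(h)\,\dd(\cdot,h)\big(|\Delta_h(X,q)|+\mu^{1/2}|\Delta_h(R,p)|\big)\,dh.$$
The last factor in the integrand is $\lesssim(1+\mu|h|)\min(B\mu^{-\kappa},\mu^{-1/12})$. So \eqref{dbound} gives
\begin{equation}\label{Ebound}
\|\EE_\mu\|_{L^\infty}\lesssim\min(B^2\mu^{-2\kappa},\mu^{5/12}d_\mu),\qquad\|\EE_\mu\|_{L^2}\lesssim\min(B\mu^{-\kappa},\mu^{-1/12})\,d_\mu.
\end{equation}
The main term of \eqref{recover} is an integral of $y$-translates of $(U_\lambda,V_\lambda)$ against a kernel of size $O(k_\mu)$. This kernel is the same for both components, so null forms are preserved.

\subsection{Estimates in holomorphic coordinates}

\begin{prop}\label{conf}
The bounds \eqref{kS} and \eqref{kR} hold. There is $\Lambda_0=\Lambda_0(K)$ such that
\begin{equation}\label{B1}
[\theta_\mu\theta_\nu]+[\theta_\mu u_\nu]\lesssim\mu^{-2\kappa}d_\nu\qquad\text{if }\mu\le\nu/\Lambda_0.
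\end{equation}
If $m_1,m_2$ are symbols at frequency $\mu$, acting in $\alpha$, and $(f,g)$ is $(p,q)$ or $(R,X)$, then
\begin{align}
[m_1f\,\overline{m_2g}-m_1g\,\overline{m_2f}]&\lesssim\mu^{-1/2-2\kappa}d_\mu,\label{B2}\\
\|\D_\alpha(m_1p\,\overline{m_2p})\|_{L^2L^2}&\lesssim\mu^{-2\kappa}d_\mu.\label{B3}
\end{align}
\end{prop}

\begin{proof}
The bounds \eqref{kS} and \eqref{kR} follow from \eqref{recover}, \eqref{Ebound} and \eqref{L4}. In \eqref{kR}, the constant in front of the main term depends only on the bounds for $|X|^{\pm1}$, hence only on $K_0$.

For the bilinear bounds, insert \eqref{recover} in each factor. The product of the main terms is controlled by averages of translates of the expressions in \eqref{L3}, \eqref{L1} and \eqref{L2} respectively. For \eqref{B3} we first use the product rule, and then apply \eqref{recover} also to the symbols $i\xi m_j(\xi)/\mu$.

With $\nu=\mu$ in the last two cases, the terms containing an error are bounded, after normalization, by
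$$\|\EE_\mu\|_{L^2L^\infty}\,d_\nu+\big\|B\mu^{-\kappa}\|\EE_\nu\|_{L^2}\big\|_{L^2_t}\lesssim\mu^{-2\kappa}d_\nu.\qedhere$$
\end{proof}

We now fix $\Lambda\ge C_0\Lambda_0$, with $C_0$ large. From \eqref{kS} we also get
\begin{equation}\label{dstr}
\|\dd(\cdot,h)\|_{L^2L^\infty}\lesssim T^{1/3}(1+\lambda|h|)\lambda^{5/12}d_\lambda.
\end{equation}
Lemma \ref{freeze}(i) at $t=0$ gives $\|u_\lambda(0)\|_{L^2}\le C_0c_\lambda$, and we have $a^\lambda(0)\le C_0$. Hence \eqref{kE} follows from \eqref{energy} and \eqref{kY}. Only \eqref{kY} remains to be proved.

\section{Estimates on the Coefficients}\label{s:coef}

\subsection{Multilinear bounds}
Let $Q_{\mu\nu}=\int|\Delta_h\theta_\mu||\Delta_h\theta_\nu|\,h^{-2}\,dh$. We expand $\NN_h[f,g]$ as the sum over $\mu,\nu$ of
$$\NN_h^{\mu\nu}=i(\Delta_hg_\mu\,\Delta_h\bar f_\nu-\Delta_hf_\mu\,\Delta_h\bar g_\nu).$$

\begin{lem}\label{multi}
\begin{enumerate}[i)]
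\item If $\mu\le\nu/\Lambda_0$, then $\|Q_{\mu\nu}\|_{L^2L^2}\lesssim\ell_{\mu\nu}\,\mu^{-2\kappa}d_\nu$.
\item If $\mu\le\nu$ and $\mu\le\lambda/\Lambda_0$, then each of
$$\{Q_{\mu\nu},\theta_\lambda\}_\lambda,\qquad\{Q_{\mu\nu},u_\lambda\}_\lambda,\qquad\Big\|\int|\Delta_h\theta_\mu||\Delta_h\theta_\nu||\Delta_h\theta_\lambda|\,\frac{dh}{h^2}\Big\|_{L^1L^2}$$
is $\lesssim T^{1/3}\ell_{\mu\nu}\,\mu^{-2\kappa}\nu^{-\kappa}d_\lambda$.
\item If $\mu\sim\nu$ and $(f,g)$ is $(R,X)$ or $(p,q)$, then $\int\|\NN_h^{\mu\nu}\|_{L^2L^2}\,h^{-2}\,dh\lesssim\mu^{1/2-2\kappa}d_\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $|\Delta_h\theta_\mu|\lesssim\mu|h|\,k_\mu*|\theta_\mu|$ for $|h|\le1/\mu$. Otherwise we bound the two translates separately. This produces the kernel \eqref{ell}. Then (i) follows from \eqref{B1}. For (ii), put $\theta_\nu$ in $L^2L^\infty$ by \eqref{basic}, and apply \eqref{B1} to the factors of frequencies $\mu$ and $\lambda$.

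For (iii) and $|h|\le1/\mu$, the operator $\Delta_hS_\mu P$ is $\mu h$ times a symbol at frequency $\mu$, and we apply \eqref{B2} on the diagonal. For $|h|>1/\mu$, expanding the differences gives four expressions of the form \eqref{B2}, with relative shifts $0$ or $\pm h$.
\end{proof}

\subsection{The transport coefficient and the Taylor coefficient}

\begin{lem}\label{coef}
We have
\begin{gather}
\|M^{(\nu)}\|_{L^2L^2}+\|M[p,q]^{(\nu)}\|_{L^2L^2}+\|S_\nu^yM\|_{L^2L^2}\lesssim\nu^{1/6}d_\nu,\label{M2}\\
\{M,u_\lambda\}_\lambda+\{D^\lambda a^\lambda,u_\lambda\}_\lambda\lesssim T^{1/3}d_\lambda.\label{Mu}
\end{gather}
\end{lem}

\begin{proof}
The terms of $M$ with input frequencies $\mu\le\nu$ are $O(\mu^{-1/2}Q_{\mu\nu})$. Parts (i) and (iii) of Lemma \ref{multi} then give $\|M^{(\nu)}\|_{L^2L^2}\lesssim\nu^{1/2-2\kappa}d_\nu$, and likewise for $M[p,q]$. With Lemma \ref{freeze}(i), this proves \eqref{M2}.

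The part of $M$ with $\nu>\lambda/\Lambda$ is $O(\lambda^{1/6-\sigma_0})=O(\lambda^{-5/12})$ in $L^2L^2$, while $\|u_\lambda\|_{L^2L^\infty}\lesssim T^{1/3}\lambda^{5/12}d_\lambda$. The remaining part is bounded by
$$Q^\flat=\sum_{\mu\le\nu\le\lambda/\Lambda}\mu^{-1/2}Q_{\mu\nu}.$$
Lemma \ref{multi}(ii) gives $\{Q^\flat,u_\lambda\}_\lambda\lesssim T^{1/3}d_\lambda$, because $2\kappa<\frac12<3\kappa$ implies
\begin{equation}\label{sum}
\sum_{\mu\le\nu}\mu^{-1/2}\ell_{\mu\nu}\,\mu^{-2\kappa}\nu^{-\kappa}<\infty.
\end{equation}
This proves the bound for $M$ in \eqref{Mu}.

Next, $D^\lambda a^\lambda-J_\lambda D_tA^{[\lambda]}$ is the integral of $(\beta^\lambda(y)-\beta(y'))\D_yA^{[\lambda]}(y')$ against the kernel of $J_\lambda$. Since $|\D_yA^{[\lambda]}|\lesssim\lambda$, it is controlled by averages of $|M|$, as in \eqref{betadiff}. It therefore suffices to show
\begin{equation}\label{DtA}
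|D_tA^{[\lambda]}|\lesssim B^3+Q^\flat.
\end{equation}
Write $S=S_{\le\lambda/\Lambda}$ and $f=SR$. Differentiating under the integral,
$$D_tA^{[\lambda]}=2\Re\la D_tf,\bar f\ra+\frac1{2\pi}\int\frac{\Delta_hb}{h^2}\,\D_h|\Delta_hf|^2\,dh.$$
The functions $b$ and $f$ are bounded, and have norm $O(B)$ in $C^{1/2+\kappa}$. By Young's estimate for Stieltjes integrals of H\"older functions \cite{Young}, the region $|h|\sim H\le1$ contributes $O(B^3H^{3\kappa-1/2})$ to the last integral. A unit interval at distance $n\ge1$ contributes $O(B^2n^{-2})$. So this integral is $O(B^3)$.

For the first term, \eqref{ww} gives
$$D_tf=i-iA\,SX-i[S,A]X+[b\D_\alpha,S]R.$$
By \eqref{Aholder} and the H\"older bounds for $b$ and $R$, both commutators are $O(B^2\lambda^{-2\kappa})$ in $L^\infty$, and their pieces of frequency $\nu\gtrsim\lambda$ are $O(B^2\nu^{-2\kappa})$. So, like $A$, they have norm $O(B^2)$ in $C^{2\kappa}$. Hence
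$$|\Delta_hD_tf|\lesssim|\Delta_hSX|+B^2|h|^{2\kappa}.$$
The first term contributes $O(Q^\flat)$. The second contributes $O(B^3)$, since $3\kappa>\frac12$. This proves \eqref{DtA}.
\end{proof}

\begin{lem}\label{Acomm}
If $\nu\ge\lambda/C_0$, then
$$\Big\|\int k_\lambda(h)\,\big|A^{[\lambda]}(\alpha)-A^{[\nu]}(\alpha+h)\big|\,|\theta_\nu(\alpha+h)|\,dh\Big\|_{L^1L^2}\lesssim T^{1/3}\lambda^{-1/2}d_\nu.$$
Also $\|(A^{[\lambda]}-a^\lambda)V_\lambda\|_{L^1L^2}\lesssim T^{1/3}\lambda^{-1/2}d_\lambda$.
\end{lem}

\begin{proof}
We have $|A^{(\mu)}|\lesssim\sum_{\mu'\le\mu}(\mu'\mu)^{-1/2}Q_{\mu'\mu}$. For $\mu\le\nu/\Lambda_0$, Lemma \ref{multi}(ii) gives
$$\{A^{(\mu)},\theta_\nu\}_\nu+\mu^{-1}\{\D_\alpha A^{(\mu)},\theta_\nu\}_\nu\lesssim T^{1/3}\mu^{-3\kappa}d_\nu,$$
and the same with $u_\nu$ in place of $\theta_\nu$. By our choice of $\Lambda$, this applies to every piece of $A^{[\lambda]}$ and $A^{[\nu]}$. Summing, and using $\frac12<3\kappa<1$, we get
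$$\|(A^{[\lambda]}-A^{[\nu]})\theta_\nu\|_{L^1L^2}+\lambda^{-1}\{\D_\alpha A^{[\lambda]},\theta_\nu\}_\nu\lesssim T^{1/3}\lambda^{-1/2}d_\nu,$$
again also with $u_\nu$. Both claims follow on bounding differences of $A^{[\lambda]}$ by integrals of its derivative.
\end{proof}

\section{Estimates on the Source Terms}\label{s:src}

In view of \eqref{Mu}, the next proposition completes the proof of \eqref{kY}, and hence of Theorem \ref{main}.

\begin{prop}\label{source}
We have
$$\lambda^{1/2}\|D^\lambda U_\lambda+ia^\lambda V_\lambda\|_{L^1L^2}+\|D^\lambda V_\lambda-\D_yU_\lambda\|_{L^1L^2}\lesssim T^{1/3}d_\lambda.$$
\end{prop}

\begin{proof}
We apply $\Pi_\lambda$ to \eqref{peq} and \eqref{qeq}. Let $\rho=\frac12$ for the first equation and $\rho=0$ for the second. We must bound all errors by $T^{1/3}\lambda^{-\rho}d_\lambda$ in $L^1L^2$.

Call a function \emph{negligible of order $\rho$} if it is a sum over $\nu$ of terms with $\alpha$-spectrum $O(\nu)$ and $L^1L^2$ norm $\lesssim T^{1/3}\nu^{-\rho}d_\nu$. The operator $\PP$ preserves this class. By Lemma \ref{freeze}(i) and $\rho+\sigma_1<\frac32$, applying $\Pi_\lambda$ to a negligible function gives an acceptable error.

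\

\emph{Step 1. The transport term.} Let $f=p$ or $f=q$, and let $f^\flat=\sum_{\lambda/8\le\nu\le8\lambda}\Pi_\nu f$. Then
$$D^\lambda\Pi_\lambda f-\Pi_\lambda D_tf=\big(\beta^\lambda\Pi_\lambda-\Pi_\lambda\beta\big)\D_yf^\flat-\Pi_\lambda\big(\beta\,\D_y(f-f^\flat)\big).$$
The first term is acceptable by \eqref{betadiff} and \eqref{Mu}.

In the second, the piece $S^y_\nu(f-f^\flat)$ is $O(B\nu^{-\kappa-\rho})$ in $L^\infty$. It interacts only with frequencies of $\beta$ of size $\gtrsim\max(\lambda,\nu)$. By \eqref{M2}, this term is bounded by
$$T^{1/3}\Big(\sum_{\nu\le\lambda}\lambda^{-5/6}d_\lambda\,\nu^{1-\kappa-\rho}+\sum_{\nu>\lambda}\nu^{1/6-\kappa-\rho}d_\nu\Big)\lesssim T^{1/3}\lambda^{-\rho}d_\lambda.$$

\

\emph{Step 2. The cubic terms.} Expand $\TT X$ and $\TT R$ dyadically, and let $\mu_1\le\mu_2\le\mu_3$ be the three input frequencies. Let $\pi$ be the product of $\mu_j^{-1/2}$ over the factors of type $R$ or $\bar R$. Each term has spectrum $O(\mu_3)$, and its $L^1L^2$ norm is at most a constant times
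$$T^{1/3}\,\pi\,\ell_{\mu_1\mu_2}\,\mu_1^{-2\kappa}\mu_2^{-\kappa}\,d_{\mu_3}.$$
If $\mu_1\le\mu_3/\Lambda$, this is Lemma \ref{multi}(ii), applied to each monomial. Otherwise we keep the two monomials of $\NN_h^{\mu\nu}$ together, use Lemma \ref{multi}(iii), and put the third factor in $L^2L^\infty$.

In $\TT X$ we have $\pi\le\mu_1^{-1/2}$. So $\TT X$ is negligible of order $0$, by \eqref{sum}.

In $\TT R$ we have $\pi\lesssim(\mu_1\mu_3)^{-1/2}$, unless the factor of type $X$ or $\bar X$ has frequency $\nu$ and both others have frequency at most $\nu/\Lambda$. Thus, up to negligible terms of order $\frac12$,
$$\TT R=\sum_\nu\Big(i\la X_\nu,\bar R^\nu,R^\nu\ra-i\la\bar X_\nu,R^\nu,R^\nu\ra\Big),\qquad R^\nu=S_{\le\nu/\Lambda}R.$$
The second summand has positive frequencies, so $\PP$ annihilates it. Since $X_\nu\bar R^\nu$ is holomorphic, \eqref{two} and \eqref{three} show that the first summand equals $i(A^{[\nu]}-1)X_\nu$.

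\

\emph{Step 3. The Taylor coefficient.} Only frequencies $\nu\ge\lambda/16$ contribute to
$$S_\lambda\PP\sum_\nu(A^{[\nu]}-1)X_\nu-(A^{[\lambda]}-1)q_\lambda.$$
Writing out the kernel of $S_\lambda P$, we bound this by the sum over such $\nu$ of the integrals in Lemma \ref{Acomm}. Therefore \eqref{peq} becomes
$$D_tp+i\sum_\nu A^{[\nu]}q_\nu=\bar P(\bar pp_\alpha)+\big(\text{negligible of order }\tfrac12\big).$$

At a point $\alpha$, the difference $\Pi_\lambda\sum_\nu A^{[\nu]}q_\nu-A^{[\lambda]}V_\lambda$ equals $\Pi_\lambda g(\alpha)$, where
$$g=\sum_\nu\big(A^{[\nu]}-A^{[\lambda]}(\alpha)\big)q_\nu.$$
Apply Lemma \ref{freeze}(ii). The frozen operator sees only $\nu\sim\lambda$, and Lemma \ref{Acomm} bounds its contribution. For the error, \eqref{basic} and \eqref{Aholder} give
$$|\Delta_hg(\alpha)|\lesssim B^3\sum_\nu\nu^{-\kappa}\min(1,\nu|h|)\big(\nu^{-2\kappa}+\lambda^{-2\kappa}+|h|^{2\kappa}\big)\lesssim B^3\lambda^{-3\kappa}(1+\lambda|h|).$$
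By \eqref{dbound}, the error is $O(B^3\lambda^{-1/2}d_\lambda)$ in $L^2$, which is acceptable. Lastly, Lemma \ref{Acomm} allows us to replace $A^{[\lambda]}V_\lambda$ by $a^\lambda V_\lambda$.

\

\emph{Step 4. The quadratic term in \eqref{qeq}.} The function $g=\bar PM[p,q]$ has positive frequencies in $\alpha$, so the frozen operator in Lemma \ref{freeze}(ii) annihilates it. By \eqref{M2} we have $\|S_\nu g\|_{L^2L^2}\lesssim\nu^{-5/12}$, and hence $\|\Delta_hg\|_{L^2L^2}\lesssim|h|^{5/12}$. With \eqref{dstr},
$$\|\Pi_\lambda g\|_{L^1L^2}\lesssim\int k_\lambda(h)\|\dd(\cdot,h)\|_{L^2L^\infty}\|\Delta_hg\|_{L^2L^2}\,dh\lesssim T^{1/3}d_\lambda.$$

\

\emph{Step 5. The quadratic term in \eqref{peq}.} Let
$$g=\bar P(\bar pp_\alpha)=\sum_\mu\bar Pg^\mu,\qquad g^\mu=\bar p_\mu\,\D_\alpha S_{\le4\mu}p.$$
By \eqref{basic}, $\|g\|_{C^{2\kappa}}\lesssim B^2$. By \eqref{B1} and \eqref{B3},
\begin{equation}\label{gmu}
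\|\D_\alpha g^\mu\|_{L^2L^2}\lesssim\mu^{1-2\kappa-\sigma_0}\le\mu^{1/12}.
\end{equation}

Here we need one more term in the expansion of the kernel \eqref{kernel} of $\Pi_\lambda$. Let $E(h)=\int_0^h\Delta_{h'}\Gamma(\alpha)\,dh'$. Since $Y'-\gamma=\gamma^2\Delta_h\Gamma+O(|\Delta_h\Gamma|^2)$, Taylor's formula and \eqref{dbound} give
$$k(Y)Y'=\gamma k(\gamma h)+\gamma^2\D_h\big(k(\gamma h)E(h)\big)+O\big(B|h|^\kappa\,\dd(\alpha,h)\,k_\lambda(h)\big).$$
The first term annihilates $g$. The remainder has integral zero, so we may pair it with $\Delta_hg$. It contributes $O(B^3\lambda^{-3\kappa}d_\lambda)$ in $L^2$, which is acceptable.

The middle term contributes $-\gamma^2\int k(\gamma h)E(h)g_\alpha(\alpha+h)\,dh$. The kernel $k(\gamma h)$ selects negative frequencies of size $\lambda$, while $g_\alpha$ has positive frequencies. So the parts of $E$ which are polynomial in $h$, or come from $\bar q$, or from $q_\nu$ with $\nu\le\lambda/C_0$, give zero. What is left is
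$$\gamma^2\sum_{\nu>\lambda/C_0}\int k(\gamma h)\,\big(\D_\alpha^{-1}q_\nu\cdot\D_\alpha S_{\le4\nu}\,g\big)(\alpha+h)\,dh.$$
It suffices to bound the product inside the integral by $T^{1/3}\nu^{-1/2}d_\nu$ in $L^1L^2$.

For the terms $g^\mu$ with $\mu\le\Lambda\nu$, the bounds \eqref{kS} and \eqref{gmu} give
$$T^{1/3}\nu^{-1}\nu^{5/12}d_\nu\,\nu^{1/12}=T^{1/3}\nu^{-1/2}d_\nu.$$
For $\mu>\Lambda\nu$, only frequencies comparable to $\mu$ in the second factor of $g^\mu$ contribute, and this part of $g^\mu$ is $O(B\mu^{-\kappa}|\theta_\mu|)$. The kernel of $\D_\alpha S_{\le4\nu}\bar P$ is $O(\nu^2(1+\nu|h|)^{-2})$. By \eqref{B1}, these terms contribute at most
$$T^{1/3}\sum_{\mu>\Lambda\nu}\mu^{-\kappa}[\theta_\nu\theta_\mu]\lesssim T^{1/3}\nu^{-3\kappa}d_\nu\le T^{1/3}\nu^{-1/2}d_\nu.$$
This completes the proof.
\end{proof}

\end{document}
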